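\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\si}{\sigma}\newcommand{\la}{\lambda}\newcommand{\de}{\delta}
\newcommand{\ve}{\varepsilon}\newcommand{\vp}{\varphi}\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}\newcommand{\wt}{\widetilde}\newcommand{\ff}{\mathfrak f}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\End}{\operatorname{End}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Arithmetic monodromy of commuting differential operators]
{Arithmetic monodromy of the commuting differential operators associated to complex curves}
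\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Introduction}
In \cite{BD}, A. Beilinson and V. Drinfeld attached to a complex curve $X$ of genus $g\ge2$ a family of $3g-3$ commuting differential operators on the moduli space of $SL_2$-bundles, the quantum Hitchin system. B. Enriquez and G. Felder \cite{EF} obtained explicit lifts $T_z$ of these operators to a moduli space of $B$-bundles, from the Knizhnik-Zamolodchikov-Bernard connection at the critical level.

A joint eigenvalue of these operators is a projective structure on $X$. Its monodromy lifts to a Zariski dense representation $\si:\pi_1(X)\to SL_2(\CC)$. The joint eigenfunctions form a local system of rank
$$N=2^{3g-3}$$
on the variety of very stable bundles. This is the generic part of the Hecke eigensheaf with eigenvalue $\si$, which Drinfeld \cite{Dr} constructed for any irreducible $\si$. (The two constructions agree by the uniqueness of eigensheaves, which follows from \cite{GR}; see also \cite{Fr}. Our proofs only use Drinfeld's.) The geometric Langlands correspondence thus turns $\si$ into a linear group $\Ga_\si\subset GL_N(\CC)$, the monodromy group of the eigenfunctions.

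In this paper, we show that $\Ga_\si$ is an arithmetic group as soon as $\si$ is integral. Let $K$ be the field generated by the numbers $(\tr\si(\ga))^2$. If the traces of $\si$ are algebraic integers, then for any curve of genus $g\ge2$,
\begin{equation}\label{intro}
\Ga_\si\ \text{ has finite index in }\
\begin{cases} Sp_N(\cO_K)& \text{for $g$ even},\\ O_N(\cO_K)&\text{for $g$ odd},\end{cases}
\end{equation}
where the groups on the right are those of a suitable lattice (Thm.\ \ref{main}). Every number field occurs. For an arbitrary Zariski dense $\si$, and so for every eigenvalue of the quantum Hitchin system, we prove a version of (\ref{intro}) which makes sense over the finitely generated field $K$: the group $\Ga_\si$ contains the elementary matrices of two opposite unipotent radicals, with coefficients in a ring whose field of fractions is $K$.

The rank $N$ was computed by Deligne (see \cite{La}, Rem.\ 5.5.2). The closest work on the local system itself is that of Donagi, Pantev and Simpson \cite{DPS}, who describe its Higgs bundle, and its singularities when $g=2$. The question whether a monodromy group is arithmetic goes back to Griffiths and Schmid \cite{GS}. It is not decided by the Zariski closure: among the hypergeometric groups dense in $Sp_4$, some are arithmetic \cite{SV} and some have infinite index \cite{BT}. Over $\ZZ$, the classical criteria are those of Janssen \cite{Ja} and Ebeling \cite{Eb}, applied by Beauville \cite{Be} to hypersurfaces. They do not cover our case, in which the coefficient ring is arbitrary. As Venkataramana did for the Burau representation \cite{Ve}, we proceed by filling a unipotent radical.

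Like the operators $T_z$, our computations take place on a space of $B$-bundles. There the local system is the homology of a family of hyperplane sections (sect.\ \ref{lifts}). In sect.\ \ref{van}, we study its vanishing cycles. We find a four-dimensional space of them on which $\Ga_\si$ acts through $\si\otimes\si$; this is how the whole field $K$ enters. In sect.\ \ref{zar}, we carry out the preliminary step of computing the Zariski closure. The unipotent elements are constructed in sect.\ \ref{unip}. When $g$ is odd, the local monodromies that we use are involutions, and unipotent elements have to be drawn from a non-isolated singularity. This is done in the appendix.

\section{Lifts of the eigensheaves to $Bun_B$}\label{lifts}

Let $X$ be a smooth compact complex curve of genus $g\ge2$, and $M$ the moduli space of stable rank two bundles on $X$ with trivial determinant. Let $\si:\pi_1(X)\to SL_2(\CC)$ have Zariski dense image; we use the same letter for the local system. Set
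$$K=\QQ\big((\tr\si(\ga))^2,\ \ga\in\pi_1(X)\big).$$
This field is unchanged if $\ga$ is restricted to a subgroup of finite index \cite{Vi}.

\subsection{Drinfeld's construction}
Fix a line bundle $\cL$ of large degree. Set $d=\deg\Omega_X\cL^2$ and $P=|\Omega_X\cL^2|\subset S^dX$. Then $d$ is even, and $n=\dim P=d-g$ has the parity of $g$. A point $e$ of the dual space $\check P=\PP H^1(X,\cL^{-2})$ defines both a hyperplane $H_e\subset P$ and an extension
\begin{equation}\label{ext}
0\to\cL^{-1}\to E_e\to\cL\to0 .
\end{equation}
Let $\si^{(d)}$ be the sheaf of $S_d$-invariants in the direct image of $\si^{\boxtimes d}$ to $S^dX$. We use the following results of Deligne, Drinfeld and Laumon (\cite{Dr,La}; see also \cite{DPS}, sect.\ 13).

(D1) $H^*(P,\si^{(d)})=0$.

(D2) On a dense open subset of $\check P$, the local system $e\mapsto H^{n-1}(H_e,\si^{(d)})$ is the pull-back by $e\mapsto E_e$ of a local system on a dense open subset of $M$. The latter is the generic part of the Hecke eigensheaf. It does not depend on $\cL$ and has rank $N=2^{3g-3}$.

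Denote by $V$ a fiber of this local system and by $\Ga=\Ga_\si\subset GL(V)$ its monodromy group. Where $E_e$ is stable, the map $e\mapsto E_e$ is smooth, and its fiber over $E$ is a dense open subset of $\PP H^0(E\otimes\cL)$. Therefore $\Ga$ may be computed on $M$ or on $\check P$.

\begin{thm}\label{main}
1) $V$ has a $\Ga$-invariant $K$-structure $V_K$, with an invariant nondegenerate bilinear form which is skew for $g$ even and symmetric for $g$ odd. $\Ga$ is Zariski dense in the isometry group $G$ of this form.

2) There are a subring $R$ of $K$ with field of fractions $K$, and two opposite proper parabolic $K$-subgroups of $G^0$, with the following property. The Lie algebra of each of the two unipotent radicals has a $K$-basis $(\xi_i)$ such that $\exp(R\,\xi_i)\subset\Ga$ for all $i$.

3) Assume that the traces of $\si$ are algebraic integers. Then $\Ga$ preserves an $\cO_K$-lattice in $V_K$, and has finite index in the stabilizer of this lattice in $G(K)$.
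\end{thm}

The proof is completed in sect.\ \ref{end}.

\begin{cor}
Let $K$ be a number field and $g\ge2$. There are a curve of genus $g$ and an eigenvalue of its quantum Hitchin system, such that the monodromy group of the eigenfunctions is an arithmetic subgroup of $Sp_N$ ($g$ even) or of a form of $O_N$ ($g$ odd) over $K$.
\end{cor}

{\em Proof.} Write $K=\QQ(\theta)$ with $\theta$ integral, and map the surface group, through a free quotient, onto the group generated by $\left(\begin{smallmatrix}1&\theta\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. By \cite{GKM}, any non-elementary representation in $SL_2(\CC)$ is the monodromy of a projective structure. \hfill\qed

\subsection{Hyperplane sections}\label{strata}
We take $\cL$ general. By Sard's theorem, $P$ is then transversal to the stratification of $S^dX$ by the multiplicities of divisors. By a stratum of $P$ we mean a connected component of an induced stratum. The preimage $\wt P$ of $P$ in $X^d$ is smooth. At each point, the image of the differential of $\wt P\to P$ is the tangent space of a stratum. So the preimage $\wt H_e$ of $H_e$ is singular exactly above the points where $H_e$ is tangent to a stratum.

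Let $U\subset\check P$ be the set of $e$ such that $\wt H_e$ is smooth. Its complement is the union of the dual varieties of the strata. By biduality, a general point of a hypersurface component of $\check P-U$ is tangent to only one stratum, at only one point. For $e$ in $U$, Poincar\'e duality gives
\begin{equation}\label{V}
V=H_{n-1}(\wt H_e,\si^{\boxtimes d})^{S_d}.
\end{equation}
Since $d$ is even, $\si^{\boxtimes d}$ is an orthogonal local system. The intersection form $\pr{\,}{\,}$ on $V$ is therefore nondegenerate, skew for $g$ even and symmetric for $g$ odd.

\begin{lemma}\label{irr}
$\Ga$ acts irreducibly on $V$, with traces in $K$. If the traces of $\si$ are algebraic integers, so are the eigenvalues of the elements of $\Ga$.
\end{lemma}

{\em Proof.} On the open set of reduced divisors, $\si^{(d)}$ is an irreducible local system, because its pull-back to $X^d$ is. The Abel map from this open set is smooth and surjective, with connected fibers. By \cite{No}, Lemma 1.5, the fundamental group of its general fiber has normal image, with quotient $H_1(X,\ZZ)$. If $\si^{(d)}$ were reducible on this subgroup, Clifford theory would give a character $\eta\ne1$ of $H_1(X,\ZZ)$ with $(\si\otimes\eta)^{(d)}\simeq\si^{(d)}$, hence $\si\otimes\eta\simeq\si$. This is impossible for a Zariski dense $\si$.

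Now $\si^{(d)}|_P[n]$ is a summand of a finite direct image of a local system on the smooth variety $\wt P$. It is thus an intermediate extension, hence a simple perverse sheaf. The Radon transform of a simple perverse sheaf without cohomology is simple \cite{Br}, so (D1) implies that $V$ is irreducible.

An automorphism of $\CC$ fixing $K$ takes $\si$ to $\si\otimes\eta$, for some character $\eta$. The local system $\eta^{\boxtimes d}$ comes from the Picard variety, so it is equivariantly trivial on $\wt P$. By (\ref{V}), the traces of $\Ga$ are fixed by this automorphism.

Finally, if $\si$ has integral traces, it preserves a lattice over the integers of some number field. By (\ref{V}), so does $\Ga$. \hfill\qed

\section{Vanishing cycles}\label{van}

\subsection{Double divisors}\label{double}
Fix a theta-characteristic $\kappa$ and set $Y=\{2D,\ D\in|\kappa\cL|\}\subset P$. A point $e$ defines a quadratic form $q_e(\vp)=e(\vp^2)$ on $H^0(\kappa\cL)$. By (\ref{ext}), its kernel is $H^0(E_e\otimes\kappa)$. The hyperplane $H_e$ is tangent to $Y$ at $2\operatorname{div}\vp$ if and only if $\vp$ lies in this kernel. So the dual variety of $Y$ is the irreducible hypersurface
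$$W=\{\det q_e=0\}.$$
$W$ is smooth where the kernel is a line. The rest of $W$ has codimension $\ge3$ in $\check P$: if $\vp_1,\vp_2$ are independent vectors of the kernel, then $\vp_1^2,\vp_1\vp_2,\vp_2^2$ are independent and conormal to the locus of constant rank.

Let $D=\operatorname{div}\vp$ be reduced, and fix a local coordinate centered at each $x\in D$. A divisor near $2D$ consists of points $a_x\pm z_x$; set $y_x=z_x^2$. Local coordinates on $P$ are the $y_x$ together with coordinates on $Y$. On $\wt P$, the $y_x$ are replaced by the $z_x$, and the stabilizer in $S_d$ is the group of their sign changes.

The hyperplanes tangent to $Y$ at $2D$ are the linear combinations of the evaluations at the points of $D$. Their local equations are
\begin{equation}\label{F}
F=\sum_{x\in D}\la_x u_x\cdot(a_x^2-y_x),
\end{equation}
where the $\la_x$ are constants and the $u_x$ are functions equal to $1$ at $2D$. If $\ker q_e$ is a line and no $\la_x$ vanishes, $F$ has a Morse singularity on $\wt P$. In the part of $W$ where the kernel is a line, this leaves out two irreducible divisors: $W'$, where some $\la_x$ vanishes, and $W''$, where $D$ is not reduced.

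The fiber of $\si^{\boxtimes d}$ above $2D$ is $\otimes_x(\si_x\otimes\si_x)$. The vectors which are odd under each sign change form a line, spanned by $\iota=\otimes_x\iota_x$, where $\iota_x$ is the generator of $\wedge^2\si_x$. Let $c$ be a cycle of $\wt H_e$ contained in our chart and odd under each sign change. The sum of the distinct translates of $c\otimes\iota$ is a vector $[c]$ of $V$. We scale the form so that $\pr{[c]}{[c']}=\pm c\cdot c'$, with a fixed sign.

The vanishing sphere of the Morse singularity above is odd under each sign change. It therefore contributes to $V$ only the multiples of its class $\de$. By the Picard-Lefschetz formula, and for a suitable choice of the fixed sign, the monodromy around $W$ is
\begin{align*}
T_\de v&=v+\pr v\de\de&&\text{for $g$ even},\\
T_\de v&=v-\pr v\de\de,\quad\pr\de\de=2&&\text{for $g$ odd}.
\end{align*}
We denote by $\Delta$ the set of all $\pm\ga\de$, $\ga\in\Ga$. Then $T_w\in\Ga$ for any $w\in\Delta$.

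\subsection{The singularity along $W'$}

\begin{lemma}\label{tac}
Near a general point of $W'$, there are vectors $\de\in\Delta$ and $\ve\in V$, and a local monodromy $T'$, such that
$$\pr\de\ve=\pm2,\qquad T'\de=\de\pm\ve .$$
The local monodromy group preserves $\CC\de+\CC\ve$, and acts on it through the group generated by $T_\de$ and $T'$. $T'$ is the monodromy around the dual of a stratum $S$ of divisors $2D'+x'+x''$.
\end{lemma}

{\em Proof.} Here $\la_{x_0}=0$ for one general point $x_0$, and the other $\la_x$ are general. By Abel's theorem, the tangent space at $2D$ to $\{y_x=0,\ x\ne x_0\}\subset P$ is the space $\mathcal T$ of all $((a_x),y_{x_0})$ such that
$$2\sum_{x\in D}a_x\omega(x)+y_{x_0}\omega'(x_0)=0\quad\text{for all }\omega\in H^0(\Omega_X).$$
The linear forms $\omega(x_0)$ and $\omega'(x_0)$ are independent, since $g\ge2$. So $\mathcal T$ injects in the space of the $(a_x)_{x\ne x_0}$. By the Cauchy-Binet formula, $\sum_{x\ne x_0}\la_xa_x^2$ is nondegenerate on any given subspace for general $\la_x$. It is thus nondegenerate on $\mathcal T$ and on $\mathcal T\cap\{y_{x_0}=0\}$.

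It follows from (\ref{F}) and the equivariant splitting lemma that $F$ has on $\wt P$ the form $z^4+(\text{sum of squares})$, with $z=z_{x_0}$. The nearby hyperplanes give the unfolding $z^4+\alpha z^2+\beta$, with $\alpha,\beta$ independent. Its discriminant has two components. The first is $\beta=0$, which is $W$. The second is $\alpha^2=4\beta$, where the double point $x_0$ is split into two points $x',x''$.

The vanishing cycles form a chain $c_-,c_0,c_+$ of type $A_3$. The cycle $c_0$ vanishes on the first component, and $c_\pm$ vanish together on the second. With suitable orientations, the odd cycles are spanned by $c_0$ and $c_++c_-$, and $c_0\cdot c_+=c_0\cdot c_-=\pm1$. Set $\de=[c_0]$ and $\ve=[c_++c_-]$, and apply the Picard-Lefschetz formula. \hfill\qed\medskip

In particular $\de\ne0$. By Lemma \ref{irr}, the $K$-span of $\Ga$ is a central simple $K$-algebra of degree $N$. It contains the rank one operator $T_\de-1$, so it is split. This gives the $K$-structure $V_K$. The invariant form is unique up to a scalar, so a multiple of it is defined over $K$. We rescale $V_K$ so that our form is $K$-valued; for $g$ odd, we do so in such a way that $\de\in V_K$.

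The sphere $c_+$ may be given any coefficient in $\si_{x'}\otimes\si_{x''}\otimes\bigotimes_{x\ne x_0}\iota_x$. Summing over translates, we get a map
\begin{equation}\label{Phi}
\End(\si_{x_0})=\si_{x'}\otimes\si_{x''}\to V .
\end{equation}
It takes the identity to a nonzero multiple of $\ve$. Its image $\Phi$ contains the image of $T'-1$. Let $\pi'$ be the kernel of $\pi_1(X)\to H_1(X,\ZZ/2)$.

\begin{prop}\label{phi}
For any $\ga',\ga''$ in $\pi'$, some element of $\Ga$ preserves $\Phi$ and acts on it by $\pm\si(\ga')\otimes\si(\ga'')$. The map (\ref{Phi}) is injective. For $g$ even, $\Phi$ is isotropic. For $g$ odd, $T'$ is an involution and $\Phi$ is its $(-1)$-eigenspace.
\end{prop}

{\em Proof.} Move $x'$ along $\ga'$ and $x''$ along $\ga''$, keeping them distinct. Since these loops are trivial modulo $2$, the square root $\cO(D')$ of $\Omega_X\cL^2(-x'-x'')$ returns to itself. The reduced divisors in its linear system which avoid $x',x''$ form a connected set. So the motion lifts to a loop in $S$.

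The hyperplanes tangent to $S$ at a given point form a projective space, and the non-general tangent hyperplanes have real codimension $\ge2$ in the conormal bundle. After a small perturbation, our loop therefore lifts to a loop of general tangent hyperplanes. Push it off into $U$. Along the resulting loop, the vanishing sphere returns to itself up to orientation, and its coefficient is transported in $\si^{\boxtimes d}$. As $\wedge^2\si$ is trivial, this proves the first claim.

The same transport shows that the kernel of (\ref{Phi}) is stable under $\pi'\times\pi'$, which acts irreducibly. Since $\ve\ne0$, the kernel is zero. Finally, a vanishing sphere of odd dimension has self-intersection zero, and one of even dimension is reversed by its own monodromy. \hfill\qed

\subsection{Null vectors in odd genus}

\begin{prop}\label{null}
a) The pair $(V,\Ga_\si)$ does not depend, up to isomorphism, on the complex structure of $X$.

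b) If $g$ is odd and $X$ is general, there are $a\in\Delta$ and linearly independent vectors $n_1,n_2$ such that
$$a+n_1,\ a+n_2\in\Delta,\qquad\pr a{n_i}=\pr{n_i}{n_j}=0\quad(i,j=1,2).$$
\end{prop}

{\em Proof.} This is done in the appendix. \hfill\qed\medskip

By a), we may assume in the proof of Thm.\ \ref{main} that $X$ is general.

\section{The Zariski closure}\label{zar}

Join two elements of $\Delta$ if they are not orthogonal, and call a {\it block} the linear span of a connected component of this graph. By Lemma \ref{irr}, $\Delta$ spans $V$. So $V$ is the orthogonal direct sum of the blocks, these are nondegenerate, and $\Ga$ permutes them transitively. The $T_w$, $w\in\Delta$, act irreducibly on each block. Indeed, a nonzero invariant subspace of a block is not orthogonal to all the $w$ of its component; so it contains one of them, and then all of them.

\begin{lemma}\label{local}
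Let $e\in W$ lie outside some subset of codimension $\ge3$ in $\check P$. Then the local monodromy group at $e$ preserves the block of the vanishing cycle $\de$ of $W$ near $e$.
\end{lemma}

{\em Proof.} We may assume that $\ker q_e$ is a line. Outside $W'\cup W''$, $\de$ is the vanishing cycle of a Morse point of $\wt H_e$. It is then preserved up to sign, whatever the other singularities of $\wt H_e$ are.

At a general point of $W'$, it suffices by Lemma \ref{tac} to consider $T'$. For $g$ even, $\pr\de{T'\de}\ne0$. For $g$ odd, Prop.\ \ref{null} shows that a block contains $a,n_1,n_2$; being nondegenerate, it has dimension $\ge5$. As $T'-1$ has rank $4$, $T'$ fixes a nonzero vector of each block, and so preserves each block.

Let $\Theta\subset M$ be the divisor of bundles such that $H^0(E\otimes\kappa)\ne0$. Its preimage is open in $W$. Let $E$ be general in $\Theta$, and $s$ a nonzero section of $E\otimes\kappa$, with divisor of zeroes $Z$. A presentation (\ref{ext}) of $E$ is a nowhere vanishing section $t$ of $E\otimes\cL$, and then $\vp=s\wedge t$. Since $\deg\cL$ is large, any nonzero section of $\kappa\cL(-Z)$ is obtained in this way. Some of these have a multiple zero, so $W''$ dominates $\Theta$. By (D2), the local monodromy group at a general point of $W''$ is that at a general point of $\Theta$, which is generated by $T_\de$. \hfill\qed

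\begin{prop}\label{dense}
There is only one block, and $\Ga$ is Zariski dense in $G$.
\end{prop}

{\em Proof.} Let $\mathcal P\subset\check P$ be a general plane; $\mathcal P\cap U$ carries the whole monodromy. The set of blocks defines a connected finite covering of $\mathcal P\cap U$. Complete it to a finite map $\nu:\mathcal P'\to\mathcal P$, with $\mathcal P'$ normal. The curve $C=W\cap\mathcal P$ is smooth. By Lemma \ref{local}, over a small ball around any point of $C$, the block of $\de$ defines a sheet on which $\nu$ is an isomorphism. These sheets cut out an open and closed subset of $\nu^{-1}(C)$, which maps bijectively to $C$. But $\nu^{-1}(C)$ supports an ample divisor, so it is connected. Hence $\nu$ has degree one.

Let $H$ be the identity component of the Zariski closure of $\Ga$. It contains a unipotent element $\ne1$: take $T_\de$ for $g$ even, and $T_{a+n_1}T_a$ for $g$ odd. By Clifford's theorem, $V$ is a sum of irreducible $H$-modules of equal dimension, and this dimension must then be $\ge2$. Each $T_w$ fixes a nonzero vector of such a submodule, and so preserves it. As there is only one block, $H$ is irreducible.

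A connected irreducible subgroup of $SL(V)$ normalized by a transvection is $SL(V)$ or a symplectic group. If it is normalized by a reflection, it is $SL(V)$ or a special orthogonal group (\cite{BH}, Prop.\ 6.4). So $H=G^0$. For $g$ odd, $T_\de$ lies in the other component of $G$. \hfill\qed\medskip

This proves Thm.\ \ref{main}, 1).

\section{Unipotent elements}\label{unip}

We identify the Lie algebra of $G$ with $S^2V$ for $g$ even and with $\wedge^2V$ for $g$ odd. The product $uv$ acts by $z\mapsto\pr zvu+\pr zuv$ in the first case, and by $z\mapsto\pr zvu-\pr zuv$ in the second.

Given a subring $R$ of $K$, say that a nilpotent element $\xi$ of this Lie algebra is {\it full} if $\exp(cR\,\xi)\subset\Ga$ for some nonzero $c\in R$. The set of full elements is stable under $\Ga$.

\begin{prop}\label{f}
There are a subring $R$ of $K$ with field of fractions $K$, and a $K$-subspace $\ff$ of the Lie algebra of $G$ over $K$, consisting of full elements, of the following form.

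a) For $g$ even, $\ff\otimes\CC$ is a hyperplane of $S^2\Phi$, and $\Phi$ is defined over $K$.

b) For $g$ odd, $\ff$ has the basis $n_1a,\ n_2a,\ n_1n_2$.
\end{prop}

\subsection{Proof for $g$ even}
Set $\de'=\pm T'\de$, with the sign such that $\pr\de{\de'}=2$. The products $T_\de T_{\de'}$ and $T_{\de'}T_\de$ are trivial on the orthogonal of $\CC\de+\CC\de'$. On this plane they are not scalar and have the double eigenvalue $-1$, with eigenvectors $\de-\de'$ and $\de+\de'$ respectively. Their squares are transvections, and one of these has direction $\ve$.

Identify $\Phi$ with $\End(\CC^2)$. By Prop.\ \ref{phi}, there is a constant $c\ne0$ such that $\Ga$ contains $\exp(c\,q\cdot q)$ for all $q\in\si(\pi')$, where $q\cdot q$ is the square in $S^2\Phi$. These elements commute, since $\Phi$ is isotropic. They show that $\Phi$ is defined over $K$.

There is an isomorphism $S^2\End(\CC^2)\simeq\End(S^2\CC^2)\oplus\CC$ which takes $q\cdot q$ to $(S^2q,\det q)$. Let $A\subset\End(S^2\CC^2)$ be the image of the group ring $\ZZ[\pi']$, and $\mathfrak a\ne0$ the image of the augmentation ideal. We have shown that
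$$\exp(c\,\mathfrak a)\subset\Ga .$$
The ring $A$ spans the $3\times3$ matrices over $\CC$, so it is a prime ring satisfying a polynomial identity. Let $R\subset\CC$ be its center and $k$ the field of fractions of $R$. By Posner's theorem (see \cite{Ro}), $kA$ is a central simple $k$-algebra. So $k$ is the field generated by the traces of $A$, which is $K$, and $K\mathfrak a=KA$. As $\mathfrak a$ is an $R$-module, $\ff=c\,K\mathfrak a$ consists of full elements. \hfill\qed

\subsection{Proof for $g$ odd}
If $\pr ww=2$ and $m$ is isotropic and orthogonal to $w$, a direct computation gives
\begin{equation}\label{eich}
T_{w+m}T_w=\exp(mw).
\end{equation}
So $\Ga$ contains the $\exp(n_ia)$ and their commutator $\exp(2n_1n_2)$. Set $L=Kn_1+Kn_2$. For {\it any} $w\in\Delta$, we have
$$\exp(2n_1n_2)w=w+m_w,\qquad m_w=2\big(\pr w{n_2}n_1-\pr w{n_1}n_2\big),$$
and $m_w\in L$ is orthogonal to $w$. By (\ref{eich}), $u_w=\exp(m_ww)$ belongs to $\Ga$. This element acts on $L^\perp$ by $z\mapsto z+\pr zwm_w$. So it preserves $L$ and is trivial on $L^\perp/L$. Let $\Lambda\subset SL(L)$ be the group generated by the restrictions of the $u_w$, and $R\subset K$ the ring generated by the traces of $\Lambda$.

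Let $\ff$ be as in b). The set $L_0$ of all $m\in L$ such that $\exp(ma+t\,n_1n_2)\in\Ga$ for some $t$ is an additive group. It contains $n_1,n_2$ and is stable under $\Lambda$. Since $h+h^{-1}=\tr h$ in $SL(L)$, it is an $R$-module. Taking commutators with $T_a$, we find $\exp(2ma)\in\Ga$ for all $m\in L_0$. Thus the $n_ia$ are full, and so is $n_1n_2$, by taking commutators once more. If the field of fractions of $R$ is $K$, clearing denominators shows that all elements of $\ff$ are full.

Suppose then that some automorphism $\tau$ of $\CC$ is trivial on $R$ but not on $K$. Set $\Ga^0=\Ga\cap SO(V)$. We claim that the pairs $(\ga,\ga^\tau)$, $\ga\in\Ga^0$, are Zariski dense in $SO(V)\times SO(V^\tau)$.

Otherwise, by Prop.\ \ref{dense}, Goursat's lemma and the inequality $N>8$, there is an isometry $j$ with $\ga^\tau=\pm j\ga j^{-1}$ for all $\ga\in\Ga^0$. Applying this to $T'$, we get $j\Phi=\Phi^\tau$. So $\tau$ fixes $(\tr\ga|_\Phi)^2$ whenever $\ga\in\Ga^0$ preserves $\Phi$. By Prop.\ \ref{phi}, $\tau$ fixes $(\tr\si(\ga'))^2$ for all $\ga'$ in a subgroup of index $\le2$ of $\pi'$. These numbers generate $K$, a contradiction.

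It follows from the claim that the pairs $(w,w^\tau)$, $w\in\Delta$, are Zariski dense in the product of the two quadrics $\pr ww=2$. But the polynomial
$$\tr(u_wu_{w'}|_L)=2-4\big(\pr w{n_1}\pr{w'}{n_2}-\pr w{n_2}\pr{w'}{n_1}\big)^2$$
is not constant on pairs of points of the quadric, and its values on $\Delta\times\Delta$ are fixed by $\tau$. This contradicts the density. \hfill\qed

\begin{remark}
The point is that $u_w$ is unipotent for every $w$, however general. Identities of this kind were used by Stepanov \cite{St} to describe the overgroups of elementary subgroups in Chevalley groups.
\end{remark}

\subsection{Proof of Thm.\ \ref{main}}\label{end}
Take $x=n_1$ for $g$ odd, and $x\ne0$ in $\Phi\cap V_K$ for $g$ even. The unipotent radical $U_x$ of the stabilizer of the line $Kx$ has Lie algebra $x\cdot x^\perp$. By Prop.\ \ref{f}, $\ff$ contains an element $xv$ with $v\in x^\perp$, $v\notin Kx$.

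Let $\Ga_x$ be the stabilizer of the vector $x$, and $\mathcal S\ne0$ the $K$-span of $\Ga_xv$ in $x^\perp/Kx$. Let us show that $\mathcal S$ is the whole space. For $h\in G^0(\CC)$, set
$$\ff_h=\{\xi\in h(\ff\otimes\CC)h^{-1},\ \xi x=0\}.$$
These spaces form a vector bundle over the dense open set $\mathcal U$ where their dimension is minimal. If $h\in\Ga$, then $\ff_h$ is spanned by full elements, that is, by multiples of logarithms of unipotent elements of $\Ga_x$. So it preserves $\mathcal S\otimes\CC$. By Prop.\ \ref{dense}, $\ff_h$ preserves $\mathcal S\otimes\CC$ for all $h\in\mathcal U$.

For general $h$, the action of $\ff_h$ on $x^\perp/\CC x$ is not zero. Indeed, for $g$ even, $h\Phi\cap x^\perp$ has dimension $3$ and does not contain $x$, and its symmetric square meets the hyperplane $h(\ff\otimes\CC)h^{-1}$ nontrivially. For $g$ odd, the span of $hn_1,hn_2,ha$ meets $x^\perp$ in a plane not containing $x$, whose exterior square lies in $\ff_h$.

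Now $\mathcal U$ is stable under left translation by the stabilizer of $x$ in $G^0(\CC)$. The images of the $\ff_h$ therefore span a nonzero ideal of the symplectic or orthogonal Lie algebra of $x^\perp/\CC x$. This Lie algebra is simple and acts irreducibly. So $\mathcal S=x^\perp/Kx$.

The full elements $x\cdot\ga v$, $\ga\in\Ga_x$, thus span the Lie algebra of $U_x$ for $g$ odd. For $g$ even they span it modulo $x\cdot x$, which is full, as one sees by taking commutators. Choosing a basis among these elements and rescaling it, we get the property stated in 2) for $U_x$. The opposite radical is $\ga U_x\ga^{-1}$, for any $\ga\in\Ga$ with $\pr x{\ga x}\ne0$. This proves 2).

Let us prove 3). By Lemma \ref{irr}, the traces of $\Ga$ lie in $\cO_K$. The trace form of $\End(V_K)$ being nondegenerate, the $\cO_K$-span of $\Ga$ is finitely generated. So $\Ga$ preserves a lattice. The stabilizer $G(\cO_K)$ of this lattice is discrete in $G(K\otimes\mathbb R)$.

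By 2), $\Ga$ meets $U_x(K\otimes\mathbb R)$ and an opposite group in lattices. These lattices are irreducible, since $\Ga$ injects in each simple factor. They generate a Zariski dense subgroup of the real algebraic group $G^0(K\otimes\mathbb R)$. This group has real rank $\ge2$, because $V_K$ contains an isotropic plane.

We now apply the main theorem of \cite{BM}, which for subgroups of arithmetic groups goes back to Raghunathan and Venkataramana: in a semisimple real algebraic group of real rank $\ge2$, a discrete Zariski dense subgroup containing an irreducible lattice of a nontrivial horospherical subgroup is a lattice. So $\Ga\cap G^0$ is a lattice, and $\Ga$ has finite index in $G(\cO_K)$. \hfill\qed

\begin{remark}
Our proof depends on the description (\ref{V}), which is special to rank two. We do not know whether the analogue of Thm.\ \ref{main}, 3) holds for the operators of \cite{BD,EF} attached to other simple groups.
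\end{remark}

\appendix
\section{Proof of Prop.\ \ref{null}}

\subsection{Variation of the complex structure}
Let $(X_t,\cL_t)$ be a small deformation of $(X,\cL)$. The transversality of sect.\ \ref{strata} persists. So the stratified spaces $P_t$ form a family which is trivial near each point, and so do the closed conormal varieties of their strata.

At $t=0$, a general line of $\check P$ has the following properties. It is transversal to the projection from each conormal variety. Its finitely many preimages lie over the strata themselves, and not over their boundaries. These preimages have distinct images. All these properties are open in $t$. They imply that the line meets $\check P-U$ transversally at smooth points of hypersurface components, so that by Zariski's theorem it carries the whole monodromy.

The intersection points move without collision, and over their complement the $\wt H_e$ form a smooth proper family. So $(V,\Ga_\si)$ is locally constant on Teichm\"uller space. This proves a).

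\subsection{A hyperplane tangent along a plane}
Let now $X$ be general of odd genus, and let $B\subset H^0(\Omega_X)$ be a general subspace of dimension $3$. We use two of its properties.

First, $B\cdot H^0(\Omega_X)=H^0(\Omega_X^2)$. It suffices to give one example. Let $Z$ be a sum of $g-2$ general points, and let $B$ be spanned by the pencil $H^0(\Omega_X(-Z))$ and a form without zeroes on $Z$. By the base point free pencil trick, the pencil generates $H^0(\Omega_X^2(-Z))$. The third form generates the quotient.

Second, the plane curve $X\to\PP(B^*)$ has an ordinary flex at a smooth point. For $g=3$ it is a general quartic. For $g\ge5$, $X$ is not trigonal, so the pairs $(B,x)$ where $x$ is an inflection point form an irreducible variety. This variety dominates the Grassmannian. At its general point, $B$ is spanned by general forms vanishing at $x$ to orders $0,1,3$, and the last two have no other common zero.

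Define a bundle $E$ with trivial determinant by
$$0\to\Omega_X^{-1}\to B^*\otimes\cO_X\to E\otimes\kappa\to0 .$$
By the first property, $H^0(E\otimes\kappa)=B^*$. The sections with a zero form the above plane curve in $\Pi=\PP(B^*)$. Let $s_0$ be the flex and $x_0$ its zero.

Take $\deg\cL$ large, and present $E$ as $E_{e_0}$ by a general section $t$ of $E\otimes\cL$. Then $s\mapsto s\wedge t$ identifies $\Pi$ with $\PP(\ker q_{e_0})$, and $H_{e_0}$ is tangent to $Y$ along $\Pi$. The divisor $D$ of $s_0\wedge t$ is reduced. Moreover, every conic $Q$ on $\Pi$ is the restriction of some $q_{e_1}$. Indeed, we may prescribe $t$ at six general points of $X$, so that the evaluations of $s\wedge t$ at these points are six general linear forms in $s$; their squares span the conics.

We work in the chart of sect.\ \ref{double} at $2D$. Take as coordinates on $Y$ a point $s$ of $\Pi$ and transversal coordinates $r$. The equation of $H_{e_0}$ is
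\begin{equation}\label{MB}
-\sum_{x\in D}\la_x(s)y_x+b_s(r)+O(|y|^2+|y||r|+|r|^3),
\end{equation}
where $b_s$ is a nondegenerate quadratic form.

The class $e_0$ is represented by the polar parts of the meromorphic splitting $s/(s\wedge t)$ of (\ref{ext}). So up to a unit, $\la_x(s)$ is the value of $s$ at the zero of $s\wedge t$ near $x$; this value lies in the line $\kappa\cL^{-1}$. Hence $\la_x(s_0)\ne0$ for $x\ne x_0$. Since $B^*$ generates $E\otimes\kappa$, $\la=\la_{x_0}$ is a reduced equation of the plane curve near its flex.

Consider the hyperplane $e_0-\epsilon e_1$, and rescale the $z_x$ and $r$ by $\sqrt\epsilon$. Let $\epsilon$ tend to $0$. By (\ref{MB}), after a linear change of these variables depending on $s$, the equation converges uniformly on compact sets to
\begin{equation}\label{model}
\la(s)z^2+u_1^2+\cdots+u_{n-3}^2=Q(s).
\end{equation}
Choose affine coordinates $(w,h)$ on $\Pi$ in which the curve is $h=w^3+O(w^4)$. Rescale them by $(\rho,\rho^3)$ with $\rho$ small, and then replace $h$ by $h+w$. These changes preserve the family of all conics. We may thus take in the model
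$$\la=h-(w^3-w),\qquad Q\ \text{any conic in }(w,h)\in\CC^2 .$$
Finitely many compact cycles in the smooth part of (\ref{model}) are carried by a small equivariant isotopy to $\wt H_e$, for some $e\in U$, with the same intersection numbers. The same holds along a compact path of conics.

\subsection{Construction of the cycles}
Take $Q=h^2-\eta(4-w^2)$, with $\eta>0$ small. This conic is smooth and transversal to the cubic $\la=0$.

Since $n-3$ is even, the squares $u_i^2$ are a stabilization which does not affect the intersection form (see \cite{AGV}, ch.\ 1). Explicitly, a compact $2$-cycle of the surface $\la z^2=Q$ bounds a chain in $\CC^3$. The union over this chain of the real spheres $u\in\sqrt{Q-\la z^2}\,S^{n-4}$ is a cycle of (\ref{model}). This operation preserves intersection numbers up to a fixed sign and takes vanishing cycles to vanishing cycles. The resulting cycle is odd in each $u_i$.

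Away from $\la Q=0$, the surface $\la z^2=Q$ is isomorphic to
$$\Sigma:\quad v^2=\big(h-(w^3-w)\big)\big(h^2-\eta(4-w^2)\big),\qquad v=\la z .$$
The double plane $\Sigma$ is branched along a normal crossing curve. The odd part of its homology with complex coefficients is therefore unchanged if the ramification curve is removed. Thus any finite family of odd $2$-cycles of $\Sigma$ gives vectors of $V$, with the same products up to a fixed sign.

We view $\Sigma$ as a family of affine elliptic curves over the $w$-line. For $w$ away from $0,\pm1$, let $\alpha_w$ be the loop lying over the short segment which joins the two roots $h$ of $Q$. It shrinks to a point at $w=\pm2$. Its orientation is determined by a branch of $\sqrt{w^3-w}$.

Let $\ell_1,\ell_2$ be the circles $|w+\frac12|=1$ and $|w-\frac12|=1$. Each surrounds two of the points $0,\pm1$. So the $\alpha_w$, $w\in\ell_i$, sweep out an oriented torus $n_i$.

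Over a simple arc from $-2$ to $2$ which avoids $0,\pm1$, the $\alpha_w$ sweep out a sphere. Move the two roots of $4-w^2$ along the arc until they meet. The sphere then shrinks to a node of $Q$ which is not on the cubic, that is, to a Morse point of (\ref{model}) with $z=u=0$. This corresponds to a tangency with $Y$. So the class of the sphere belongs to $\Delta$.

Let $a$ be the sphere over the upper half of the circle $|w|=2$. If the arc passes instead below $-1,0$ and above $1$, the sphere is homologous to $a+n_1$, for a suitable orientation of $n_1$. If it passes above $-1$ and below $0,1$, we get $a+n_2$. So $a$, $a+n_1$ and $a+n_2$ belong to $\Delta$.

The base of $a$ is disjoint from the $\ell_i$, so $a\cdot n_i=0$. Since $\alpha_w\cdot\alpha_w=0$, we also have $n_i\cdot n_j=0$.

It remains to show that $n_1,n_2$ are independent in $V$. In the real $(w,h)$-plane, the cubic and the thin ellipse $Q=0$ bound two lobes outside the ellipse. The first lies above it, over a subinterval of $(-1,0)$. The second lies below it, over a subinterval of $(0,1)$. Their preimages in $\Sigma$ are odd $2$-cycles $C_1,C_2$. The fiber of $C_i$ over $w$ is the loop lying over the segment from $w^3-w$ to the nearest root of $Q$, and it meets $\alpha_w$ once.

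The circle $\ell_1$ misses the base of $C_1$, and crosses that of $C_2$ once, at $w=\frac12$. The circle $\ell_2$ behaves symmetrically. So
$$n_1\cdot C_1=n_2\cdot C_2=0,\qquad n_1\cdot C_2=\pm1,\qquad n_2\cdot C_1=\pm1 .$$
Therefore $n_1$ and $n_2$ are linearly independent in $V$. This proves b). \hfill\qed

\end{document}
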